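\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\er}{\mathrm{e}}
\newcommand{\ir}{\mathrm{i}}
\newcommand{\dr}{\mathrm{d}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\od}{\mathrm{od}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\balpha}{\bm{\alpha}}
\newcommand{\bell}{\bm{\ell}}
\newcommand{\bzeta}{\bm{\zeta}}
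\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\tilde}{\widetilde}

\begin{document}
\title{Steklov spectral determination of curvilinear polygons\\ with an analytic corner}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that two generic curvilinear polygons with the same Steklov spectrum are congruent,
provided that they are real analytic near one pair of corresponding vertices. The genericity
conditions involve only the angles and the side lengths. No symmetry or convexity is assumed,
and away from that vertex the sides are arbitrary smooth curves. Without analyticity, we show
that the spectrum determines the Taylor series of the curvature and the complete asymptotic
expansion of the Riemann map at every vertex. Only the eigenvalues modulo $O(m^{-\infty})$ are
used. The main tools are a secular equation valid to all orders, which accounts for the
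interaction of the corners through the interior, and a Mellin analysis of the Steklov problem
in a sector.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{The inverse Steklov problem in the plane}
On a bounded simply connected Lipschitz domain $\Omega\subset\mathbb{R}^2$ with outer unit normal
$\nu$, the Steklov problem
\[
\Delta u=0\quad\text{in }\Omega,\qquad \partial_\nu u=\lambda u\quad\text{on }\partial\Omega
\]
has eigenvalues $0=\lambda_1(\Omega)<\lambda_2(\Omega)\le\dots\to\infty$. The inverse problem
asks how much of $\Omega$ can be recovered from this sequence; see the surveys \cite{GP,CGGS}.

For smooth boundaries the eigenvalue asymptotics carry very little information. By \cite{Ro,Ed},
any two smooth simply connected domains of equal perimeter satisfy
\begin{equation}\label{eq:close}
\lambda_m(\Omega)-\lambda_m(\tilde\Omega)=O(m^{-\infty}),\qquad m\to\infty .
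\end{equation}
The exact spectrum does not determine the domain either: Hu, Shi and Tang \cite{HST} have found
non-congruent isospectral domains that are strictly convex and real analytic. The uniqueness
theorems we know of in the literature concern finite-dimensional families, such as discs
\cite{GPPS}, circular annuli \cite{JW}, and triangles and some other straight polygons
\cite{D1,D2}.

\begin{definition}
Two domains are \emph{strongly quasi-isospectral} if they satisfy \eqref{eq:close}.
\end{definition}

Isospectral domains are, of course, strongly quasi-isospectral. We show that corners reverse the
picture described above: for a large infinite-dimensional class of curvilinear polygons,
\eqref{eq:close} alone implies congruence. The model for this result is Zelditch's theorem
\cite{Ze} that the Laplace spectrum determines generic analytic domains with a mirror symmetry,
which is proved by recovering the Taylor series of the boundary at the ends of a bouncing ball
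orbit. Here a vertex takes the place of the orbit, and no symmetry is needed.

\subsection{Quasi-eigenvalues of a curvilinear polygon}
A \emph{curvilinear $n$-gon} $\cP$ is a bounded simply connected Lipschitz domain whose boundary
consists of $n$ arcs $I_1,\dots,I_n$, numbered clockwise and $C^\infty$ up to their endpoints.
The side $I_j$ has length $\ell_j$, and it meets $I_{j+1}$ at the vertex $V_j$ with interior
angle $\alpha_j$. Indices are taken modulo $n$. As in \cite{LPPS,KLPPS}, we always assume that
$0<\alpha_j<\pi$. Set
\[
\gamma_j:=\frac{\pi}{\alpha_j}>1,\qquad \mu_j:=\frac{\pi\gamma_j}{2}.
\]
The \emph{characteristic polynomial} of $\cP$ is
\[
F_{\balpha,\bell}(\sigma):=\sum_{\bzeta\in\{\pm1\}^n,\ \zeta_1=1}\cos(\sigma\,\bzeta\cdot\bell)
\prod_{j:\ \zeta_j\ne\zeta_{j+1}}\cos\mu_j\ -\ \prod_{j=1}^n\sin\mu_j .
\]
Its non-negative roots $\sigma_1\le\sigma_2\le\dots$, counted with multiplicity (half the
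multiplicity at zero), are the \emph{quasi-eigenvalues}. A polygon is \emph{admissible} if none
of its angles has the form $\pi/(2k+1)$ and no non-trivial combination of the $\ell_j$ with
coefficients $0,\pm1$ vanishes. We shall use two known results.

\begin{theorem}[{Levitin, Parnovski, Polterovich and Sher \cite{LPPS}}]\label{thm:LPPS}
For every curvilinear polygon, $\lambda_m-\sigma_m\to0$ as $m\to\infty$.
\end{theorem}

\begin{theorem}[{Krymski, Levitin, Parnovski, Polterovich and Sher
\cite[Theorems 1.9 and 1.13]{KLPPS}}]\label{thm:KLPPS}
If $\lambda_m(\cP)-\lambda_m(\tilde\cP)\to0$, then $\cP$ and $\tilde\cP$ have the same
characteristic polynomial. Suppose in addition that both are admissible and that $\cP$ has no
angle of the form $\pi/(2k)$. Then, after renumbering the vertices of $\tilde\cP$ and possibly
reflecting it, $\tilde\bell=\bell$ and $\cos\tilde\mu_j=\pm\cos\mu_j$ for all $j$.
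\end{theorem}

The characteristic polynomial contains no information about the shape of the sides. Galkowski,
Malagutti and Wang \cite{GMW} have refined Theorem \ref{thm:LPPS} using matching conditions that
depend on derivatives of the curvature at the vertices. Their error is
$O(m^{-2\min\gamma_j+\epsilon})$, and Galkowski and Wang \cite{GW} have shown that, in general, no
formula based on local data can do better. For the inverse problem this is an obstacle: the
contributions of all but finitely many derivatives of the curvature are smaller than the
non-local terms.

\subsection{Main results}
In Section \ref{sec:inverse} we introduce three explicit sequences of non-zero meromorphic
functions of $\gamma\in(1,\infty)$, denoted $\mathsf E_k$, $\mathsf O_k$ $(k\ge1)$ and
$\mathsf B_M$ $(M\ge2)$. Let $\mathcal X$ be the countable set of their zeros.

\begin{definition}
A curvilinear $n$-gon with $n\ge3$ is \emph{non-resonant} if
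\begin{enumerate}
\item[(i)] $\ell_1,\dots,\ell_n$ are linearly independent over $\mathbb Q$;
\item[(ii)] $1,\gamma_1,\dots,\gamma_n$ are linearly independent over $\mathbb Q$;
\item[(iii)] no $\gamma_j$ belongs to $\mathcal X$.
\end{enumerate}
\end{definition}

These conditions hold for all $(\balpha,\bell)$ outside a countable union of hypersurfaces, and
they put no other restriction on the sides. A non-resonant polygon is admissible, and its angles
are distinct. Call a vertex \emph{analytic} if both adjacent sides are real analytic near it, up
to and including the endpoint.

\begin{theorem}\label{thm:main}
Let $\cP$ be a non-resonant curvilinear $n$-gon. Let $\tilde\cP$ be a curvilinear polygon that
is admissible or has at most $n$ vertices, and that is strongly quasi-isospectral to $\cP$. If
$\cP$ and $\tilde\cP$ have analytic vertices with the same angle, then they are congruent.
\end{theorem}

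In particular, \emph{a non-resonant $n$-gon with real analytic sides is determined by its
Steklov spectrum among all $n$-gons with real analytic sides}. Theorem \ref{thm:main} is deduced
from the following result, which needs no analyticity.

\begin{theorem}\label{thm:smooth}
Let $\cP$ and $\tilde\cP$ be as in Theorem \ref{thm:main}, but with no assumption of
analyticity. After renumbering the vertices of $\tilde\cP$ and possibly reflecting it, the
following holds.
\begin{enumerate}
\item[\rm(a)] $\tilde\bell=\bell$ and $\tilde\balpha=\balpha$.
\item[\rm(b)] The curvatures of $I_j$ and $\tilde I_j$, as functions of arc length, have the same
Taylor series at both endpoints, for every $j$.
\item[\rm(c)] Move $\tilde\cP$ so that $\tilde V_j=V_j$ and the corresponding sides are tangent
there. Then there are conformal maps of $\cP$ and $\tilde\cP$ onto the upper half-plane that
send $V_j$ to $0$ and have the same complete asymptotic expansion at $V_j$.
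\end{enumerate}
\end{theorem}

\begin{remark}
We do not know whether Theorem \ref{thm:main} remains true for sides that are merely smooth, or
whether condition (iii) can be dropped. Resonant polygons and angles larger than $\pi$ are not
treated here. The admissibility assumption on $\tilde\cP$ is the one made in \cite{KLPPS}.
\end{remark}

The proof has two parts. Put $h=1/\lambda$ and $\eps_j=h^{\gamma_j}$. To a polygon with irrational
$\gamma_j$ we attach a \emph{secular series} $\cF(x)$. It is a formal series in
$h,\eps_1,\dots,\eps_n$, whose coefficients are polynomials in $\log h$ and trigonometric
polynomials in $x\in(\mathbb R/2\pi\Z)^n$. Its leading term, at $x=\sigma\bell$, is a multiple
of $F_{\balpha,\bell}(\sigma)$.

\begin{theorem}\label{thm:secular}
Let $\cP$ and $\tilde\cP$ be strongly quasi-isospectral curvilinear $n$-gons, $n\ge3$, with the
same rationally independent side lengths $\bell$ and with all $\gamma_j,\tilde\gamma_j$
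irrational. Then $\cF=\tilde\cF$ as formal series in real powers of $h$ and powers of $\log h$.
\end{theorem}

In the second part we recover the geometry from $\cF$. Condition (ii) separates the monomials in
the $\eps_j$, and so removes the obstacle mentioned above. The terms free of $\eps$ and the terms
in $\eps_j\eps_l$ together give one complex series at each vertex, in which all non-local
quantities cancel. This series determines the curvature to all orders. The pure powers of
$\eps_j$ then determine the Riemann map.

The construction of $\cF$ follows the method of matched asymptotic expansions \cite{MNP}. At
leading order it reproduces the quasimodes of \cite{LPPS}, which are built from the sloping beach
solutions of Peters \cite{Pe}. The use of the Mellin transform for the sloping beach problem is
classical; see \cite{Eh} and the references there. The idea of reading local data from ratios of
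Fourier coefficients comes from \cite{KLPPS}.

\section{Model problems at a vertex}\label{sec:model}
In this section $\alpha\in(0,\pi)$ is fixed, $\gamma=\pi/\alpha$ is irrational, and
\[
\mu:=\frac{\pi\gamma}{2},\qquad \tau:=\frac{\pi(\gamma-1)}{4}.
\]
Let $W=\{r\er^{\ir\theta}:|\theta|<\alpha/2\}$ be the sector with sides
$W_\pm=\{\theta=\pm\alpha/2\}$. Set
\[
z_\pm:=r\er^{\ir(\alpha/2\mp\theta)},\qquad \omega:=z_-^{\gamma},\qquad
\psi_m:=r^{m\gamma}\sin\big(|m|\gamma(\theta+\alpha/2)\big)\quad(m\in\Z\setminus\{0\}).
\]
Thus $\psi_m=\Im\omega^m$ and $\psi_{-m}=-\Im\omega^{-m}$ for $m\ge1$. We identify $\mathbb C$
with $\mathbb R^2$ and write $[a,a']:=\Im(\bar aa')$.

\subsection{Normal coordinates}\label{sub:normal}
Place a vertex $V_j$ with angle $\alpha$ at the origin, so that $I_j$ is tangent to $W_-$ and
$I_{j+1}$ to $W_+$. There is a unique formal series $\Phi(z)=z+\sum_{k\ge1}\phi_kz^{k+1}$ that
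maps $W_\mp$ to the Taylor expansions of these two sides. Indeed, $\phi_k$ first enters the normal
displacement of $W_\pm$ at order $r^{k+1}$, through $\Im(\phi_k\er^{\pm\ir k\alpha/2})$. These two
real linear forms are independent, because $\sin k\alpha\ne0$.

By Borel's lemma, $\Phi$ is the Taylor series of a diffeomorphism between neighbourhoods of the
origin in $\overline W$ and in $\overline\cP$. In the resulting \emph{normal coordinates}, the
Steklov problem takes the form
\begin{equation}\label{eq:normal}
\Delta u=0\quad\text{in }W,\qquad \partial_\nu u=\lambda\rho_\pm(r)u\quad\text{on }W_\pm,
\end{equation}
up to operators whose coefficients are \emph{flat}, that is, vanish to infinite order at $0$. Here
$\rho_\pm=|\partial_r\Phi|\sim1+\sum_{k\ge1}\rho_k^\pm r^k$, and
$\Theta_\pm(r):=\int_0^r\rho_\pm$ is arc length. From now on we regard $\rho_\pm$ and $\Theta_\pm$
as formal power series. The number $\rho_k^\pm$ equals
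$(k+1)\Re(\phi_k\er^{\pm\ir k\alpha/2})$ plus a function of $\phi_1,\dots,\phi_{k-1}$. Hence
\emph{the numbers $\rho_k^\pm$ determine $\Phi$, and with it the Taylor series of both sides}.

\subsection{The straight sector}
For $-1<\Re s<2$ define
\[
E(s):=\exp\int_0^\infty\frac{\sinh((1-2s)t)\,(\tanh\gamma t-\tanh t)}{2t\sinh t}\,\dr t,\qquad
C(s):=E(s)\cos\frac{\pi s}{2},\qquad S(s):=\frac{\sin(\pi s/2)}{E(s)}.
\]
Expanding $\tanh$ in exponentials and using the product formula for the tangent gives
\[
\int_0^\infty\cosh(2st)(\tanh\gamma t-\tanh t)\frac{\dr t}{t}
=\log\frac{\tan(\pi s/2)}{\tan(\alpha s/2)},\qquad |\Re s|<1 .
\]
It follows that
\begin{equation}\label{eq:CS}
C(s+1)=-\tan\frac{\alpha s}{2}\,C(s),\qquad S(s+1)=\cot\frac{\alpha s}{2}\,S(s),\qquad
C(s)S(s)=\frac{\sin\pi s}{2}.
\end{equation}
So $C$ and $S$ extend to meromorphic functions, jointly in $s$ and $\gamma>1$. Write $\log E$ as a
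principal value integral over $\mathbb R$ and shift the contour. The pole at $t=0$ shows that,
in vertical strips, as $\Im s\to+\infty$,
\begin{equation}\label{eq:CSasy}
C(s)\sim\tfrac12\,\er^{-\ir\pi s/2-\ir\tau},\qquad
S(s)\sim\tfrac{\ir}{2}\,\er^{-\ir\pi s/2+\ir\tau},
\end{equation}
with exponentially small relative errors, locally uniformly in $\gamma$. The behaviour as
$\Im s\to-\infty$ follows by conjugation.

By \eqref{eq:CS}, $S>0$ on $(0,1+\gamma)$. The zeros of $S$ are $1+(2m+1)\gamma+i$ and
$-2m\gamma-i$, and its poles are $1+(2m+2)\gamma+i$ and $-(2m+1)\gamma-i$, where $m,i\ge0$ are
integers. The quotient $S(s+\gamma)/C(s)$ is $1$-periodic, holomorphic for $|\Re s|<1$, and tends
to $1$ as $\Im s\to\pm\infty$. Therefore
\begin{equation}\label{eq:dual}
S(s+\gamma)=C(s).
\end{equation}
Finally, put
\[
\cU_\ev:=\Gamma C,\qquad \cU_\od:=\Gamma S,\qquad
D_\ev(s):=-s\tan\frac{\alpha s}{2},\qquad D_\od(s):=s\cot\frac{\alpha s}{2}.
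\]
For either parity, $\cU(s+1)=D(s)\cU(s)$.

A \emph{term of degree} $\kappa$ is a finite sum $r^\kappa\sum_pf_p(\theta)\log^pr$ with smooth
$f_p$. All expansions below are asymptotic expansions that may be differentiated with respect to
$r\partial_r$ and $\partial_\theta$.

\begin{definition}
Let $\cA$ be the space of real functions $u$, smooth on $\overline W\setminus\{0\}$, with the
following properties. At $0$, the function $u$ expands as a constant plus terms of positive
degrees $m\gamma+i$, with integers $m,i\ge0$. At infinity, there are polynomials $P_\pm$ such that
\[
u-\Re\big(P_+(z_+)\er^{\ir z_+}+P_-(z_-)\er^{\ir z_-}\big)
\]
expands in terms whose degrees tend to $-\infty$ and lie in the sets $m\gamma+\Z$, $m\ne0$. The
\emph{amplitudes} of $u$ are $a_+(u):=P_+(0)$ and $a_-(u):=\overline{P_-(0)}$.
\end{definition}

For $u\in\cA$ we define the Mellin transform $\hat u(s,\theta)=\int_0^\infty r^{s-1}u\,\dr r$ by
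continuing $\int_0^1$ and $\int_1^\infty$ meromorphically. A term of degree $\kappa$ at either end
produces a pole at $s=-\kappa$. For the waves we use
\begin{equation}\label{eq:wave}
\int_0^\infty r^{s-1}\exp(\ir r\er^{\ir\varphi})\,\dr r=\Gamma(s)\er^{\ir s(\pi/2-\varphi)},
\qquad 0\le\varphi\le\alpha .
\end{equation}
Once the waves are subtracted, $\hat u$ decreases rapidly in vertical strips. If $u$ is harmonic
and even (odd) in $\theta$, then $\hat u(s,\theta)=\hat u(s,\alpha/2)\chi(s,\theta)$, where
\[
\chi_\ev=\frac{\cos s\theta}{\cos(\alpha s/2)},\qquad
\chi_\od=\frac{\sin s\theta}{\sin(\alpha s/2)},\qquad \partial_\theta\chi(s,\alpha/2)=D(s).
\]

\begin{lemma}\label{lem:solve}
Let $f$ be smooth on $\overline W$ and zero near $0$. Let $f_\pm$ be smooth on
$W_\pm\setminus\{0\}$, with expansions at $0$ as in the definition of $\cA$. Suppose that $f$ and
$f_\pm$ decrease rapidly at infinity with all derivatives. Then the problem
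\[
\Delta u=f\quad\text{in }W,\qquad \partial_\nu u-u=f_\pm\quad\text{on }W_\pm
\]
has a solution in $\cA$ with constant $P_\pm$ whose degrees at infinity have the form
$-m\gamma-i$, $m\ge1$, $i\ge0$. The homogeneous problem has an even solution $u_\ev$ and an odd
solution $u_\od$ of this kind, with
\begin{equation}\label{eq:amp}
\hat u_\ev=\cU_\ev\chi_\ev,\quad a_\pm(u_\ev)=\er^{\pm\ir\tau};\qquad\qquad
\hat u_\od=\cU_\od\chi_\od,\quad a_\pm(u_\od)=-\ir\er^{\mp\ir\tau}.
\end{equation}
\end{lemma}

\begin{proof}
We treat even and odd data separately, and omit the parity from the notation. Let $v(s,\theta)$
solve $(\partial_\theta^2+s^2)v=\widehat{r^2f}$ with $v(s,\pm\alpha/2)=0$. It decreases rapidly in
vertical strips, and its poles lie in $\gamma\Z\setminus\{0\}$. With
$\hat u=Y(s)\chi+v$, the boundary condition becomes
\begin{equation}\label{eq:diff}
Y(s+1)=D(s)Y(s)+g(s),\qquad g(s):=\partial_\theta v(s,\alpha/2)-\hat f_+(s+1).
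\end{equation}
The function $g(s)/\cU(s+1)$ is holomorphic for $-1<\Re s<0$ and decreases rapidly in vertical
strips. Define
\[
Q(s):=\frac{1}{2\ir}\int_{\Re t=-1/2}\frac{g(t)}{\cU(t+1)}\cot\pi(t-s)\,\dr t,
\qquad |\Re s|<\tfrac12 .
\]
By Plemelj's formula, $Q$ extends meromorphically with $Q(s+1)-Q(s)=g(s)/\cU(s+1)$, and it is
holomorphic for $|\Re s|<1$. In every vertical strip, $Q(s)=Q_\pm+O(|s|^{-\infty})$ as
$\Im s\to\pm\infty$, with constants $Q_-=\overline{Q_+}$. Then $Y=\cU Q$ solves \eqref{eq:diff}.

In $|\Re s|<1$, the only possible pole of $Y$ is a simple one at $0$, in the even case.
By \eqref{eq:diff}, the other poles lie at $1+m\gamma+i$ with $m\ge1$, $i\ge0$, and at
$-m\gamma-i$ with $m,i\ge0$. In particular $Y$ is holomorphic for $0<\Re s<1+\gamma$.

As $\Im s\to+\infty$,
\[
\chi=\er^{\ir s(\alpha/2-\theta)}\pm\er^{\ir s(\alpha/2+\theta)}+O(\er^{-\alpha\Im s}).
\]
Together with \eqref{eq:CSasy}, \eqref{eq:wave} and $\alpha<\pi$, this shows that $Y\chi+v$ differs
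by a rapidly decreasing function from the transform of
$\Re(a\er^{\ir z_+}\pm a\er^{\ir z_-})$. Here $a=\overline{Q_+}\er^{\ir\tau}$ in the even case and
$a=-\ir\overline{Q_+}\er^{-\ir\tau}$ in the odd case. Invert the difference along $\Re s=1/2$ and
add the waves. This gives a solution $u$, and shifting the contour gives its expansions at $0$ and
at infinity. Taking $f=f_\pm=0$ and $Q=1$ gives \eqref{eq:amp}.
\end{proof}

\subsection{Inner solutions}
Boundary values of degree $\kappa\ne0$ always extend to a harmonic term of degree $\kappa$. The
extension is unique unless $\kappa=m\gamma$. In that case it is unique modulo $\psi_m$, and may
contain one more power of $\log r$. We fix a linear choice of extensions, depending only on
$\alpha$. Solving $u=h\rho_\pm^{-1}\partial_\nu u$ recursively, we obtain for each $m\ne0$ a formal
solution of \eqref{eq:normal},
\[
U_m^{\rm out}=\psi_m+\sum_{i\ge1,\ k\ge0}h^if_{i,k},\qquad
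f_{i,k}\text{ a harmonic term of degree }m\gamma-i+k .
\]
As $\gamma$ is irrational, a new logarithm can appear only when $i=k$. So $f_{i,k}$ has degree at
most $k$ in $\log r$. Rescaling gives
\begin{equation}\label{eq:scale}
U_m^{\rm out}(hz)=h^{m\gamma}\,U_m^{\rm in}(z).
\end{equation}
Here $U_m^{\rm in}$ is a \emph{series in $h$}. By this we mean a formal power series whose
coefficients are polynomials in $\log h$, with constant term free of $\log h$. The phrase ``at
$h=0$'' refers to that constant term. Each coefficient of $U_m^{\rm in}$ is a formal expansion at
infinity, and $U_m^{\rm in}$ solves the rescaled problem
\begin{equation}\label{eq:inner}
\Delta u=0\quad\text{in }W,\qquad \partial_\nu u=\rho_\pm(hr)u\quad\text{on }W_\pm .
\end{equation}

At $h=0$, every formal solution of \eqref{eq:inner} at infinity with degrees in the sets
$m\gamma+\Z$, $m\neq0$, is a combination of the $U_m^{\rm in}$. Indeed, its leading term vanishes
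on $W_\pm$ and is thus a multiple of some $\psi_m$; subtract and repeat.

An \emph{inner solution} is a series in $h$ with coefficients in $\cA$ that solves
\eqref{eq:inner} and has, coefficient by coefficient, the expansion
\begin{equation}\label{eq:exp}
\Re\Big(a_+\er^{\ir\Theta_+(hz_+)/h}+\overline{a_-}\,\er^{\ir\Theta_-(hz_-)/h}\Big)
+\sum_{m\ge1}\big(A_mU_m^{\rm in}+B_mU_{-m}^{\rm in}\big)
\end{equation}
at infinity. Here $a_\pm,A_m,B_m$ are series in $h$, only finitely many $A_m$ are non-zero, and the
exponentials are expanded in powers of $h$. The solution is \emph{non-growing} if all $A_m$ vanish.

At $h=0$ the functions $u_\ev$ and $u_\od$ are non-growing solutions. By parity,
$B_m(u_\ev)=0$ for even $m$, and $B_m(u_\od)=0$ for odd $m$. The other coefficients are the
residues of \eqref{eq:amp} at $s=m\gamma$, with the sign reversed. They equal
$\frac2\alpha\Gamma(m\gamma)C(m\gamma)$ for odd $m$, and $-\frac2\alpha\Gamma(m\gamma)S(m\gamma)$
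for even $m$. By \eqref{eq:CS} and \eqref{eq:dual}, $S(s+\gamma)S(s)=\frac12\sin\pi s$. Hence they
are $(-1)^{m+1}\beta_m$, where
\begin{equation}\label{eq:beta}
\beta_m=\frac2\alpha\,C(\gamma)\,\Gamma(m\gamma)\,\vartheta_m\ne0,\qquad
\vartheta_m:=\prod_{1\le i<m/2}\frac{\sin(2i+1)\pi\gamma}{\sin2i\pi\gamma}.
\end{equation}

\begin{proposition}\label{prop:inner}
Inner solutions exist with any prescribed $a_-$ and $A_m$. All inner solutions satisfy
\begin{equation}\label{eq:scat}
a_+=T\Big(a_-+\sum_mA_md_m\Big),\qquad
B_m=-\frac{[d_m,a_-]}{2\pi mN_m}+\sum_{m'}\Sigma^{mm'}A_{m'},
\end{equation}
for certain series in $h$. Here $d_m$ is complex, $N_m$ and $\Sigma^{mm'}$ are real, $N_m(0)=1$,
and
\[
Ta=pa+q\bar a,\qquad \det T=|p|^2-|q|^2=1 .
\]
At $h=0$,
\begin{equation}\label{eq:T0}
p=\frac{1}{\sin\mu},\qquad q=-\ir\cot\mu,\qquad d_m=m\beta_m\,\mathfrak d_{m\bmod2},
\end{equation}
where $\mathfrak d_0,\mathfrak d_1\in\mathbb C$ are independent over $\mathbb R$ and do not depend
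on $m$.
\end{proposition}

\begin{proof}
Suppose that the coefficients $u_0,\dots,u_{k-1}$ have been found. Take the coefficient of $h^k$ in
\eqref{eq:exp}, setting the unknown $h^k$-coefficients of $a_+$ and $B_m$ equal to zero. Realise it
by a Borel sum that vanishes near the origin. Since \eqref{eq:exp} is a formal solution, the
remaining problem for $u_k$ has data as in Lemma \ref{lem:solve}. At infinity, the solution given
by that lemma consists of waves with constant amplitudes and a combination of the
$U^{\rm in}_{-m}|_{h=0}$. We have $[a_-(u_\ev),a_-(u_\od)]=-\sin\mu\ne0$. So we can restore the
prescribed $a_-$ by adding a combination of $u_\ev$ and $u_\od$. This proves existence.

For two inner solutions $u,u'$, Green's formula gives
\[
\int_{r=R}(u\,\partial_ru'-u'\partial_ru)\,r\,\dr\theta=0 .
\]
We compute the constant term of the expansion of this integral as $R\to\infty$. For two waves
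$\Re(aG)$ and $\Re(a'G)$ attached to the same side, with $G=\er^{\ir\Theta_\pm(hz_\pm)/h}$, the
integrand is $\frac12[a,a']\,\dr|G|^2$, the arc being oriented away from that side. Now $|G|=1$ on
that side, and each coefficient of $G$ is exponentially small on the other. So these waves
contribute $-\frac12[a,a']$. Waves attached to different sides contribute nothing, and a wave and a
non-oscillating term give only oscillating terms. The pair $U^{\rm in}_m,U^{\rm in}_{m'}$ can give
degree zero only if $m'=-m$. For $m\ge1$, write its contribution as $-\pi mN_m$. A direct
computation with $\psi_{\pm m}$ gives $N_m(0)=1$. Thus
\begin{equation}\label{eq:green}
[a_-,a_-']-[a_+,a_+']=2\pi\sum_{m\ge1}mN_m\,(A_mB_m'-B_mA_m').
\end{equation}

Choose non-growing solutions with $a_-=1$ and $a_-=\ir$; their amplitudes $a_+$ define $T$. By
\eqref{eq:green}, $\det T=1$. Choose also solutions with $a_-=0$ and $A_{m'}=\delta_{mm'}$, and
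denote their amplitudes $a_+$ by $Td_m$. Pairing an arbitrary inner solution with these in
\eqref{eq:green} gives \eqref{eq:scat}.

The values of $p,q$ at $h=0$ follow from \eqref{eq:amp}, since $2\tau=\mu-\pi/2$. For odd $m$, the
form $[d_m,\cdot]$ vanishes at $a_-(u_\od)$ and equals $-2\pi m\beta_m$ at $a_-(u_\ev)$. For even
$m$, it vanishes at $a_-(u_\ev)$ and equals $2\pi m\beta_m$ at $a_-(u_\od)$. This gives the formula
for $d_m$.
\end{proof}

The matrix $T$ at $h=0$ is the vertex transfer matrix of \cite{LPPS}.

\section{Proof of Theorem \ref{thm:secular}}
In this section $n\ge3$ and all $\gamma_j$ are irrational. Objects from Section \ref{sec:model}
attached to $V_j$ carry the index $j$, and expansions at $V_j$ are written in normal coordinates.

\subsection{Outer solutions}
We use the following case of Kondrat'ev's theorem \cite{Ko}. If the right-hand side and the
boundary values of a Dirichlet problem for $\Delta$ in $\cP$ are smooth, and flat at the vertices,
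then its $H^1$ solution has an expansion $\sum_{m\ge1}c_m\psi_m$ at each vertex. No other terms
occur, because in normal coordinates the operator is a flat perturbation of a multiple of $\Delta$.

\begin{lemma}\label{lem:outer}
For each $l$ and each $m'\ge1$ there is a formal power series $H_{l,m'}=\sum_{i\ge0}h^iH^{(i)}$ of
harmonic functions in $\cP$, smooth up to the open sides, such that $H_{l,m'}=h\partial_\nu H_{l,m'}$
on the sides and
\[
H_{l,m'}\sim\delta_{jl}\,U^{\rm out}_{j,-m'}+\sum_{m\ge1}G_{jl}^{mm'}\,U^{\rm out}_{j,m}
\qquad\text{at }V_j,
\]
with real power series $G_{jl}^{mm'}$ in $h$. Moreover, $G_{jl}^{11}(0)>0$ for $j\ne l$.
\end{lemma}

\begin{proof}
Suppose that $H^{(0)},\dots,H^{(i-1)}$ and the corresponding coefficients of the $G_{jl}^{mm'}$ are
known. We need a harmonic function $H^{(i)}$ with boundary values $\partial_\nu H^{(i-1)}$ (zero if
$i=0$). At each vertex, take the coefficient of $h^i$ in the required expansion, omitting the
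unknown $h^i$-coefficients of $G_{jl}^{mm'}$. Realise it by a Borel sum supported near that vertex.
The remaining Dirichlet problem has flat data. The expansions of its solution supply the unknown
coefficients.

Let $w$ map $\cP$ conformally onto the upper half-plane, with $w(V_j)=0$. Applying Kondrat'ev's
theorem to $\Im w$, cut off near $V_j$, we get
\begin{equation}\label{eq:varphi}
w\sim\varphi(\omega)\quad\text{at }V_j,
\end{equation}
for a real formal power series $\varphi$ with $\varphi(0)=0$. This is Lehman's expansion \cite{Le},
written in normal coordinates. Since $|w|\asymp r^{\gamma_j}$ \cite[Theorem 3.9]{Po}, we have
$\varphi'(0)>0$. If also $w(V_l)=\infty$, then $H_{l,1}|_{h=0}$ is a positive multiple of $\Im w$.
Hence $G_{jl}^{11}(0)>0$.
\end{proof}

\subsection{The secular series}
We look for an approximate eigenfunction whose expansion near $V_j$ consists of waves with incoming
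amplitude $a_j$ and outgoing amplitude $a_j^+$, and of
$\sum_m(A_{j,m}U^{\rm out}_{j,m}+B_{j,m}U^{\rm out}_{j,-m})$. By \eqref{eq:scale}, the corresponding
inner solution has coefficients $\eps_j^mA_{j,m}$ and $\eps_j^{-m}B_{j,m}$. Proposition
\ref{prop:inner} and Lemma \ref{lem:outer} lead to the equations
\begin{equation}\label{eq:match}
\begin{gathered}
a_j^+=T_j\Big(a_j+\sum_m\eps_j^mA_{j,m}d_{j,m}\Big),\qquad
A_{j,m}=\sum_{l,m'}G_{jl}^{mm'}B_{l,m'},\\
B_{j,m}=\eps_j^m\Big(-\frac{[d_{j,m},a_j]}{2\pi mN_{j,m}}
+\sum_{m'}\Sigma_j^{mm'}\eps_j^{m'}A_{j,m'}\Big).
\end{gathered}
\end{equation}
Iteration solves them uniquely as formal series in $h,\eps_1,\dots,\eps_n$, linear over
$\mathbb R$ in $a=(a_1,\dots,a_n)$. The result is
\begin{equation}\label{eq:bigT}
a_j^+=(\mathbf Ta)_j=T_ja_j-\sum_{l}\sum_{m,m'\ge1}\eps_j^m\eps_l^{m'}
\frac{G_{jl}^{mm'}}{2\pi m'N_{l,m'}}\,[d_{l,m'},a_l]\,T_jd_{j,m}+\cdots,
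\end{equation}
where each omitted term contains at least two factors $G^{mm'}_{jl}$, and each such factor comes
with $\eps_j^m\eps_l^{m'}$. Propagation along the sides requires
\begin{equation}\label{eq:system}
a_{j+1}-\er^{\ir x_{j+1}}(\mathbf Ta)_j=0,\qquad j=1,\dots,n,
\end{equation}
with $x=\lambda\bell$. We now treat $x$ as an independent variable on the torus.

Let $\mathcal T$ be the space of trigonometric polynomials in $x$ of degree at most one in each
variable. The determinant of the real $2n\times2n$ system \eqref{eq:system} has coefficients in
$\mathcal T$. Indeed, $x_j$ occurs only in two rows, through a rotation matrix, and the part
quadratic in the entries of that matrix is a multiple of its determinant, which is $1$. At $\eps=0$
the determinant of the system is
\[
\det(I-\mathsf M)=2-\tr\mathsf M,\qquad
\mathsf M:=\er^{\ir x_1}T_n\er^{\ir x_n}T_{n-1}\cdots\er^{\ir x_2}T_1 .
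\]
Acting on $(a,\bar a)$, the map $T_j$ has matrix entries $T_j^{++}=p_j$, $T_j^{+-}=q_j$,
$T_j^{-+}=\bar q_j$, $T_j^{--}=\bar p_j$. Therefore
\begin{equation}\label{eq:trace}
\tr\mathsf M=\sum_{\bzeta\in\{\pm1\}^n}\er^{\ir\bzeta\cdot x}\prod_{j=1}^nT_j^{\zeta_{j+1}\zeta_j},
\end{equation}
and this has mean zero over the torus.

\begin{definition}
The \emph{secular series} $\cF(x)$ of $\cP$ is the determinant of the system \eqref{eq:system},
divided by its mean over the torus. Its term at $h=\eps=0$ is denoted by $\cF_0(x)$.
\end{definition}

Thus $\cF|_{\eps=0}=1-\frac12\tr\mathsf M$. By \eqref{eq:T0} and \eqref{eq:trace},
\begin{equation}\label{eq:F0}
F_{\balpha,\bell}(\sigma)=-\cF_0(\sigma\bell)\prod_j\sin\mu_j .
\end{equation}
Substituting $\eps_j=h^{\gamma_j}$ turns $\cF$ into a series in a discrete set of real powers of
$h$. \emph{Truncation at order $N$} means dropping all powers above $N$.

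\begin{lemma}\label{lem:quasi}
Given $N$, the following holds for all sufficiently large $N'$. If $\lambda$ is large and the system
\eqref{eq:system}, truncated at order $N'$, has a non-zero solution for $h=1/\lambda$ and
$x=\lambda\bell$, then $\cP$ has an eigenvalue within $O(\lambda^{-N})$ of $\lambda$.
\end{lemma}

\begin{proof}
Let $a$ be a solution of norm one. Truncate at order $N'$ the series for $A_{j,m}$ and
$\eps_j^{-m}B_{j,m}$, as well as the inner and outer solutions, and discard the indices $m>N'$.

Near the closed side $I_j$ choose a smooth complex function $Z_j$ that equals the arc length from
$V_{j-1}$ on $I_j$. We require it to satisfy the Cauchy--Riemann equations to infinite order along a
smooth extension of $I_j$, for the orientation that makes $\Im Z_j>0$ inside $\cP$. Since the
angles are less than $\pi$, we have $\Im Z_j\ge c\operatorname{dist}(\cdot,I_j)$ in $\cP$ near
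$I_j$. Let $\chi_j$ be a cut-off equal to one near $I_j$, and put
\[
u^{\rm out}:=\sum_j\chi_{j+1}\Re\big(a_j^+\er^{\ir\lambda Z_{j+1}}\big)+\sum_{l,m}B_{l,m}H_{l,m}.
\]
Each wave satisfies the boundary condition exactly on its own side. It is harmonic up to
$O(h^\infty)$, and on the other sides it is $O(h^\infty)$ at distances $\gtrsim h^{2/3}$ from the
vertices. Near $V_j$, let $u^{\rm in}_j(z/h)$ be the truncated inner solution with incoming
amplitude $a_j$ and growing coefficients $\eps_j^mA_{j,m}$. Glue $u_j^{\rm in}$ to $u^{\rm out}$
with a cut-off in the zone $r\asymp h^{2/3}$, and call the result $u$.

We estimate the terms of both series, ignoring logarithms. In an inner solution, the coefficient
of $h^k$ grows at most like $|z/h|^{2k}$, times $|z/h|^{m\gamma_j}$ for the part proportional to
$\eps_j^mA_{j,m}$. For $r\lesssim h^{2/3}$ the corresponding terms are therefore $O(h^{k/3})$ and
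$O(h^{(k+2m\gamma_j)/3})$. The $i$-th term of $B_{l,m}H_{l,m}$ is $O((h/r)^{m\gamma_l+i})$, where $r$
is the distance to the nearest vertex. This is $O(h^{(m\gamma_l+i)/3})$ for $r\gtrsim h^{2/3}$.
Each derivative costs at most a factor $h^{-1}$ in the gluing zone. So in both regions the
truncation errors are smaller than any given power of $h$ once $N'$ is large. The flat
coefficients in \eqref{eq:normal} contribute $O(h^\infty)$.

At $V_j$, the Taylor series of $Z_{j+1}$ is $\Theta_+(z_+)$, and that of $Z_j-\ell_j$ is
$-\overline{\Theta_-(z_-)}$. By \eqref{eq:scale}, \eqref{eq:match} and \eqref{eq:system}, the
functions $u_j^{\rm in}$ and $u^{\rm out}$ thus have the same expansion in the gluing zone, up to
terms of the kind just estimated. Hence, for large $N'$, we have $u\in H^1(\cP)$ and
\[
\|\Delta u\|_{L^2(\cP)}+\|\partial_\nu u-\lambda u\|_{L^2(\partial\cP)}=O(h^{N+1}),\qquad
\|u\|_{L^2(\partial\cP)}\ge c>0 .
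\]
The lower bound comes from the waves in the middle of the sides. Equip $H^1(\cP)$ with the norm
$(\int_\cP|\nabla u|^2+\int_{\partial\cP}u^2)^{1/2}$. The form $\int_{\partial\cP}uv$ defines a
compact self-adjoint operator with non-zero eigenvalues $(1+\lambda_m)^{-1}$. The spectral theorem
for this operator completes the proof.
\end{proof}

\subsection{Recovering the series from the spectrum}
Call a zero $x$ of $\cF_0$ \emph{regular} if $\bell\cdot\nabla\cF_0(x)\ne0$.

\begin{lemma}\label{lem:zeros}
An element of $\mathcal T$ that vanishes at all regular zeros of $\cF_0$ is a constant multiple of
$\cF_0$.
\end{lemma}

\begin{proof}
Set $h=0$ and write $\mathsf Ma=\er^{\ir x_1}(p'a+q'\bar a)$. Here $p',q'$ depend on
$x'=(x_2,\dots,x_n)$, and $|p'|^2=1+|q'|^2$. Since all $p_j,q_j$ are non-zero, $q'$ is a non-zero
trigonometric polynomial. Where $q'\ne0$, the function $\cF_0=1-\Re(p'\er^{\ir x_1})$ has two simple
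zeros in $x_1$.

At such a zero $\mathsf M$ has trace $2$ and is not the identity. So
$\mathsf M=I\pm[d,\cdot]\,d$ for some $d\ne0$. The derivative $\partial_{x_j}\tr\mathsf M$ is the
trace of $\ir\mathsf M'$, where $\mathsf M'$ is a cyclic rearrangement of the product $\mathsf M$.
This is conjugate to $\mathsf M$ in $SL_2(\mathbb R)$, so $\mathsf M'=I\pm[d',\cdot]\,d'$ with the
same sign. The trace of $\ir\mathsf M'$ is then $\pm|d'|^2$. All partial derivatives thus have one
sign, and the zero is regular.

If $Q\in\mathcal T$ vanishes at both zeros, then $Q(\cdot,x')=c(x')\cF_0(\cdot,x')$, where $c(x')$ is
the mean of $Q$ in $x_1$. This identity holds for a dense set of $x'$, hence everywhere. The
function $c$ is a trigonometric polynomial, and $\cF_0$ has degree exactly one in each variable.
As $Q\in\mathcal T$, the function $c$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:secular}]
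By Theorem \ref{thm:KLPPS}, \eqref{eq:F0} and the independence of the $\ell_j$, we have
$\cF_0=\tilde\cF_0$. Let $x^0$ be a regular zero. By Kronecker's theorem there are $t_k\to\infty$
with $t_k\bell\to x^0$ on the torus. For some $\delta>0$ and all large $k$, the interval
$[t_k-\delta,t_k+\delta]$ contains exactly one quasi-eigenvalue $\sigma_{m_k}$. It is simple, and
$\sigma_{m_k}-t_k\to0$. By Theorem \ref{thm:LPPS}, $\lambda_{m_k}$ is the only eigenvalue of $\cP$
within $\delta/2$ of $t_k$, and $\lambda_{m_k}\bell\to x^0$.

The determinant of the truncated system is $2\cF_0(\lambda\bell)+o(1)$, and its derivative in
$\lambda$ is bounded. It therefore has a zero at $t_k+o(1)$. By Lemma \ref{lem:quasi}, this zero is
$\lambda_{m_k}+O(t_k^{-N})$. Hence, for every $N$, all sufficiently long truncations of $\cF$ are
$O(t_k^{-N})$ at $x=\lambda_{m_k}\bell$, $h=1/\lambda_{m_k}$. The same holds for $\tilde\cF$ at
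$\tilde\lambda_{m_k}$, and so, by \eqref{eq:close}, at $\lambda_{m_k}$.

Suppose that $\tilde\cF-\cF$ is not zero, and let $h^\kappa(\log h)^pQ(x)$ be its leading term. Then
$Q(\lambda_{m_k}\bell)\to0$, so $Q(x^0)=0$. By Lemma \ref{lem:zeros}, $Q$ is a multiple of $\cF_0$.
But $Q$ has mean zero and $\cF_0$ has mean one. So $Q=0$, a contradiction.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:smooth}}\label{sec:inverse}

\subsection{Recovering the angles}
Let $\cP$ and $\tilde\cP$ be as in Theorem \ref{thm:smooth}. They have the same characteristic
polynomial, and it has $2^{n-1}$ distinct positive frequencies. If $\tilde\cP$ has at most $n$
vertices, this forces it to have exactly $n$, with the numbers $|\bzeta\cdot\tilde\bell|$,
$\zeta_1=1$, distinct and positive, and with no $\cos\tilde\mu_j$ equal to zero. So $\tilde\cP$ is
admissible in any case. By Theorem \ref{thm:KLPPS} we may assume that
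\begin{equation}\label{eq:pm}
\tilde\bell=\bell,\qquad \tilde\gamma_j\in\pm\gamma_j+2\Z .
\end{equation}
In particular, $1,\tilde\gamma_1,\dots,\tilde\gamma_n$ are rationally independent. Theorem
\ref{thm:secular} gives $\cF=\tilde\cF$. In each of these series, different monomials in
$h,\eps_1,\dots,\eps_n$ correspond to different powers of $h$.

Write $d_j:=d_{j,1}$. For $j\ne l$, let
\[
\mathsf P_{jl}:=\er^{\ir x_l}T_{l-1}\er^{\ir x_{l-1}}\cdots\er^{\ir x_{j+1}}T_j
\]
be the transfer map from $V_j$ to $V_l$ in the clockwise direction.

\begin{lemma}\label{lem:cross}
For $j\ne l$, the coefficient of $\eps_j\eps_l$ in $\cF$ is $g_{jl}\Psi_{jl}(x)$. Here $g_{jl}$ is a
real series in $h$ with $g_{jl}(0)>0$, and
\[
\Psi_{jl}:=[d_l,\mathsf P_{jl}d_j]+[d_j,\mathsf P_{lj}d_l].
\]
At $h=0$ this coefficient is not identically zero.
\end{lemma}

\begin{proof}
Only two terms of \eqref{eq:bigT} contribute, and they do so to first order. Consider the term
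$-c\,[d_l,a_l]\,T_jd_j$, where $c=G^{11}_{jl}/(2\pi N_{l,1})$. Put
$\mathsf M_l=\mathsf P_{jl}\mathsf P_{lj}$, which is conjugate to $\mathsf M$. If the vector $T_jd_j$
is added to $a_j^+$ in the system at $\eps=0$, the solution has
$a_l=(I-\mathsf M_l)^{-1}\mathsf P_{jl}d_j$. So this term changes the determinant by
\[
c\,\det(I-\mathsf M_l)\,\big[d_l,(I-\mathsf M_l)^{-1}\mathsf P_{jl}d_j\big].
\]
As $\det\mathsf M_l=1$, the adjugate of $I-\mathsf M_l$ is $I-\mathsf M_l^{-1}$. The change is thus
\[
c\,\big[d_l,(\mathsf P_{jl}-\mathsf P_{lj}^{-1})d_j\big]=c\,\Psi_{jl}.
\]
The other term is obtained by exchanging $j$ and $l$, and $\Psi_{lj}=\Psi_{jl}$. Both constants are
positive at $h=0$ by Lemma \ref{lem:outer}. Since $\Psi_{jl}$ has mean zero, the normalisation only
divides this coefficient by $2$. The two summands of $\Psi_{jl}$ depend on disjoint sets of
variables and have mean zero, and both are non-zero at $h=0$ because $d_j(0),d_l(0)\ne0$.
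\end{proof}

So the power $h^{\gamma_j+\gamma_l}$ occurs in $\cF$, and hence in $\tilde\cF$. Thus
$\gamma_j+\gamma_l=k+\sum_im_i\tilde\gamma_i$ with integers $k,m_i\ge0$. By \eqref{eq:pm} and
condition (ii), $m_j=m_l=1$ and all other $m_i$ vanish. Therefore
$\gamma_j+\gamma_l\ge\tilde\gamma_j+\tilde\gamma_l$, and by symmetry equality holds. This is true for
all $j\ne l$, and $n\ge3$. Hence $\tilde\gamma_j=\gamma_j$, which proves Theorem
\ref{thm:smooth}(a). From now on, $\cF$ and $\tilde\cF$ agree monomial by monomial.

\subsection{Recovering a local invariant of each vertex}
The series $g_{jl}$ depends on the whole polygon, but it cancels in ratios.

\begin{proposition}\label{prop:ratio}
The secular series determines, for every $j$, the complex series in $h$
\[
\mathfrak r_j:=\frac{q_j\,\overline{d_j}}{p_j\,d_j}.
\]
\end{proposition}

\begin{proof}
In \eqref{eq:trace}, divide the Fourier coefficient for which only $\zeta_j$ is negative by the one
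for which all $\zeta_i$ are positive. The quotient is
\begin{equation}\label{eq:quot1}
\frac{\overline{q_{j-1}}\,q_j}{p_{j-1}\,p_j}.
\end{equation}
Next consider $\Psi_{j,j+1}$. Its first summand depends only on $x_{j+1}$. Since $n\ge3$, the second
has the form
\[
\Im\Big(\overline{d_j}\,\er^{\ir x_j}\big(p_{j-1}\er^{\ir x_{j-1}}b
+q_{j-1}\er^{-\ir x_{j-1}}\bar b\big)\Big),
\]
where $b$ does not depend on $x_{j-1},x_j,x_{j+1}$ and is non-zero at $h=0$. The coefficients of
$\er^{\ir(x_{j-1}-x_j)}$ and $\er^{\ir(x_{j-1}+x_j)}$ in $g_{j,j+1}\Psi_{j,j+1}$ therefore have the
quotient
\begin{equation}\label{eq:quot2}
-\frac{d_j\,\overline{q_{j-1}}}{\overline{d_j}\,p_{j-1}}.
\end{equation}
All the series involved are invertible, by \eqref{eq:beta} and \eqref{eq:T0}. Dividing
\eqref{eq:quot1} by \eqref{eq:quot2} gives $-\mathfrak r_j$.
\end{proof}

\begin{remark}
The terms free of $\eps$ would not suffice. For any real series $t$ in $h$, replacing every $T_j$ by
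$\er^{\ir t}T_j\er^{-\ir t}$ leaves $\tr\mathsf M$ unchanged. They therefore miss one real parameter
at each order, which the interaction term supplies.
\end{remark}

We now fix a vertex and drop the index $j$. From $Td=pd(1+\mathfrak r)$ and $|p|^2-|q|^2=1$, we
recover the two real series
\[
\mathfrak a:=|q|^2=\frac{|\mathfrak r|^2}{1-|\mathfrak r|^2},\qquad
\mathfrak b:=\frac{|Td|^2}{|d|^2}=\frac{|1+\mathfrak r|^2}{1-|\mathfrak r|^2}.
\]
By \eqref{eq:scat}, $\mathfrak b=|a_+|^2/|a_-|^2$ for a non-growing solution with $B_1=0$. Such a
solution can be taken with leading term $u_\od$, so $\mathfrak b=1$ at $h=0$.

\subsection{Recovering the curvature}
\begin{proposition}\label{prop:linear}
For each $k\ge1$ there are meromorphic functions $\mathsf E_k$ and $\mathsf O_k$ on $(1,\infty)$,
neither identically zero, with the following property. Let $\gamma$ be irrational. Suppose that two
pairs of weights satisfy $\tilde\rho^\pm_i=\rho^\pm_i$ for $i<k$ and
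$\tilde\rho_k^\pm-\rho_k^\pm=\xi\pm\eta$. Then, modulo $h^{k+1}$,
\[
\tilde{\mathfrak a}-\mathfrak a=-\frac{2\pi\cos\mu}{\sin^3\mu}\,\mathsf E_k(\gamma)\,\xi\,h^k,\qquad
\tilde{\mathfrak b}-\mathfrak b=4\,\mathsf O_k(\gamma)\,\eta\,h^k .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: linearisation.} Let $u$ be a non-growing solution for $\rho_\pm$, with leading term
$u_0$. The construction in Proposition \ref{prop:inner} continues its first $k$ terms to a
non-growing solution $\tilde u$ for $\tilde\rho_\pm$. If $B_1(u)=0$, we can arrange
$B_1(\tilde u)=0$ by adding multiples of $u_\ev$ at orders $h^k$ and higher, since $\beta_1\ne0$.
The difference $\dot u\in\cA$ of the coefficients of $h^k$ is harmonic, and
\begin{equation}\label{eq:lin}
\partial_\nu\dot u-\dot u=(\xi\pm\eta)\,r^ku_0\quad\text{on }W_\pm .
\end{equation}
Its degrees at infinity lie in the sets $-m\gamma+\Z$ with $m\ge1$, and with $m\ge2$ if $B_1=0$. The
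amplitudes of $\tilde u$ and $u$ differ by $h^ka_\pm(\dot u)$ modulo $h^{k+1}$.

Two such solutions of \eqref{eq:lin} differ by a non-growing solution at $h=0$, to which
\eqref{eq:scat} applies. Hence the coefficients of $h^k$ in $\tilde{\mathfrak a}-\mathfrak a$ and
$\tilde{\mathfrak b}-\mathfrak b$ are linear forms in $(\xi,\eta)$ that depend only on $\alpha$ and
$k$. Reflection in the bisector changes the sign of $\eta$, preserves $\mathfrak a$, and inverts
$\mathfrak b$. So the first form is a multiple of $\xi$, and the second a multiple of $\eta$. It
remains to consider $\rho_\pm=1$ with $(\xi,\eta)=(1,0)$ and $(0,1)$. We may take $u_0$ to be
$u_\ev$ or $u_\od$, and $\dot u$ to be of the parity of the data in \eqref{eq:lin}.

\emph{Step 2: a difference equation.} Let $\cU_0$ and $\cU$ be the functions $\cU_\ev$ or $\cU_\od$
corresponding to the parities of $u_0$ and $\dot u$. Put $Q(s):=\widehat{\dot u}(s,\alpha/2)/\cU(s)$.
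The Mellin transform of \eqref{eq:lin} is
\begin{equation}\label{eq:Q}
Q(s-1)-Q(s)=g(s):=\frac{\cU_0(s+k)}{\cU(s)}.
\end{equation}
By \eqref{eq:CSasy} and \eqref{eq:wave}, in vertical strips $Q=Q_\pm+O(|s|^{-\infty})$ as
$\Im s\to\pm\infty$, where $Q_\pm$ are polynomials with conjugate coefficients. The wave
$r^i\er^{\ir r}$ contributes a multiple of $(s)_i:=s(s+1)\cdots(s+i-1)$, which vanishes at $s=0$ for
$i\ge1$. Thus
\begin{equation}\label{eq:Qplus}
\overline{Q_+(0)}=a_+(\dot u)/a_+(u_*),
\end{equation}
where $u_*$ is $u_\ev$ or $u_\od$, according to the parity of $\dot u$.

Call a pole \emph{left} if it is a non-positive integer or lies in $-m\gamma+\Z$ for some $m\ge1$.
Call it \emph{right} if it is a positive integer or lies in $m\gamma+\Z$ for some $m\ge1$. Every pole
of $Q$ is left or right. The left poles are bounded above and the right poles are bounded below.
There is no pole at $0$, because $\dot u$ tends to a constant at the vertex, and that constant is
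zero if $\dot u$ is odd.

Let $f$ be a function with such poles that equals polynomials $f_\pm$, up to $O(|s|^{-\infty})$, as
$\Im s\to\pm\infty$. Define
\[
\int^*f:=\frac{1}{2\pi\ir}\,\mathrm{f.p.}\!\!\int_{\Re s=c}f\,\dr s
+\sum_{\text{left},\ \Re s>c}\operatorname{Res}f-\sum_{\text{right},\ \Re s<c}\operatorname{Res}f .
\]
The finite part is the limit of $\int_a^bf-\int_0^bf_+-\int_a^0f_-$ as $a\to c-\ir\infty$ and
$b\to c+\ir\infty$. The result does not depend on $c$. If $f$ has no pole at $0$, a shift by one
preserves the type of each pole, and Cauchy's theorem gives
\begin{equation}\label{eq:shift}
\int^*\big(f(s-1)-f(s)\big)=\frac{1}{2\pi\ir}\int_{-1}^0(f_--f_+)\,\dr s .
\end{equation}

In both applications below, the integrand is jointly meromorphic in $(s,\gamma)$. Its poles lie at
affine functions of $\gamma$, each of a fixed type. Near any $\gamma_0>1$ we can choose a line
$\Re s=c$ that avoids them. The line integral is then analytic in $\gamma$, and each of the finitely
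many residues is meromorphic in $\gamma$. So $\int^*$ is a meromorphic function of
$\gamma\in(1,\infty)$.

\emph{Step 3: the even perturbation.} Let $(\xi,\eta)=(1,0)$. The perturbed problem has an even and
an odd non-growing solution, with amplitudes that are real multiples of $\er^{\pm\ir\tau_\ev}$ and
$-\ir\er^{\mp\ir\tau_\od}$. Here $\tau_\ev=\tau+h^k\dot\tau_\ev+\cdots$, and similarly for $\tau_\od$.
Solving for $T$ gives $q=\ir\tan(\tau_\ev+\tau_\od)$. Since $2\tau=\mu-\pi/2$, the first formula of
the proposition holds with $\pi\mathsf E_k=\dot\tau_\ev+\dot\tau_\od$.

Let $Q^\ev$ and $Q^\od$ be the functions $Q$ for $u_0=u_\ev$ and $u_0=u_\od$. The right-hand sides of
\eqref{eq:Q} are $\prod_{i=0}^{k-1}D_\ev(s+i)$ and $\prod_{i=0}^{k-1}D_\od(s+i)$. Their difference
decays exponentially in vertical strips. So for $f=Q^\ev-Q^\od$ the polynomials $f_\pm$ are constant,
and $\Im f_+=-(\dot\tau_\ev+\dot\tau_\od)$ by \eqref{eq:Qplus}. Then \eqref{eq:shift} gives
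\begin{equation}\label{eq:E}
\mathsf E_k(\gamma)=\int^*\Big(\prod_{i=0}^{k-1}D_\ev(s+i)-\prod_{i=0}^{k-1}D_\od(s+i)\Big).
\end{equation}
For $\gamma>k$, the imaginary axis separates the left poles from the right ones. Substitute
$s=\ir y/\alpha$. By dominated convergence,
\[
\lim_{\gamma\to\infty}\alpha^{k+1}\mathsf E_k(\gamma)
=\frac{1}{2\pi}\int_{-\infty}^\infty y^k\Big(\tanh^k\frac y2-\coth^k\frac y2\Big)\dr y<0 .
\]
So $\mathsf E_k$ is not identically zero.

\emph{Step 4: the odd perturbation.} Let $(\xi,\eta)=(0,1)$ and $u_0=u_\od$, with $B_1=0$. Then
$\dot u$ is even, and
\[
g(s)=(s)_k\,\frac{S(s+k)}{C(s)}.
\]
The quantities $|a_+|^2$ and $|a_-|^2$ have opposite relative variations
$\pm2h^k\Re\big(a_+(\dot u)/a_+(u_\od)\big)$. Also $a_+(u_\ev)/a_+(u_\od)=\er^{\ir\mu}$. By
\eqref{eq:Qplus}, the second formula of the proposition holds with
$\mathsf O_k=\Re\big(\er^{-\ir\mu}Q_+(0)\big)$.

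Since $\dot u$ has no terms with degrees in $-\gamma+\Z$, the function
$\widehat{\dot u}=\cU_\ev Q\chi_\ev$ has no poles in $\gamma+\Z$. Thus $Q$ has none there either.
Moreover $Q(\gamma)=0$, because $\chi_\ev$ has a pole at $\gamma$ and $\cU_\ev(\gamma)\ne0$. As $g$
vanishes at $\gamma+i$ for all $i\ge0$, so does $Q$, by \eqref{eq:Q}. Let
\[
K(s):=\pi\big(\cot\pi(s-\gamma)-\ir\big).
\]
The poles of $QK$ and $gK$ in $\gamma+\Z$ are bounded above, and in this step we count them as
\emph{left}. The function $K$ is $1$-periodic. It tends to $-2\pi\ir$ as $\Im s\to+\infty$, and to $0$
as $\Im s\to-\infty$. So \eqref{eq:shift} with $f=QK$ gives
\[
J(\gamma):=\int^*gK=\int_{-1}^0Q_+(s)\,\dr s .
\]
By \eqref{eq:CSasy}, $g_+=(-\ir)^k\er^{\ir\mu}(s)_k$. Then \eqref{eq:Q} gives
$Q_+(s)=Q_+(0)-(-\ir)^k\er^{\ir\mu}(s)_{k+1}/(k+1)$. Therefore
\begin{equation}\label{eq:O}
\mathsf O_k(\gamma)=\Re\big(\er^{-\ir\mu}J(\gamma)\big)
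+\frac{\cos(k\pi/2)}{k+1}\int_{-1}^0(s)_{k+1}\,\dr s,
\end{equation}
which is meromorphic in $\gamma$.

We claim that $\mathsf O_k$ has a pole at the even integer $N\in\{k+1,k+2\}$. Let $\gamma=N+\delta$
with $\delta$ small, and take $c=1/2$. All right poles of $g$ are then at least $1$, and all its left
poles are negative. The only residues that enter are those at the poles $i+\delta$, $1\le i\le N$, of
$K$. For $i>N-k$ they vanish, since $S(i+\delta+k)=0$. Hence
\[
J(\gamma)=\sum_{i=1}^{N-k}g(i+\delta)+\text{a function analytic at }\delta=0 .
\]
The term $g(1+\delta)$ has a simple pole at $\delta=0$, because $C$ has a simple zero at $1$ and
$S>0$ on $(0,1+\gamma)$. If $N=k+1$, it is the only term. If $N=k+2$, there is one more, and
\[
\frac{g(2+\delta)}{g(1+\delta)}=\frac{D_\od(\gamma-1)}{D_\ev(1+\delta)}
=-\frac{(\gamma-1)\tan(\alpha/2)}{(1+\delta)\tan(\alpha(1+\delta)/2)}\longrightarrow-(k+1)\ne-1 .
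\]
In both cases the sum is real and has a simple pole. Since $\cos\mu=\pm1$ at $\gamma=N$, the claim
follows. In particular, $\mathsf O_k$ is not identically zero.
\end{proof}

By Proposition \ref{prop:ratio}, $\tilde{\mathfrak a}=\mathfrak a$ and
$\tilde{\mathfrak b}=\mathfrak b$ at every vertex. By condition (iii), Proposition \ref{prop:linear}
and induction on $k$, we get $\tilde\rho_k^\pm=\rho_k^\pm$ for all $k$. As noted in Subsection
\ref{sub:normal}, this implies $\tilde\Phi=\Phi$. Theorem \ref{thm:smooth}(b) follows.

\subsection{Recovering the Riemann map}
Fix $j$, set $h=0$ and $\eps_l=0$ for $l\ne j$, and drop the index $j$ where no confusion can arise.
Compose the conformal map $w$ in \eqref{eq:varphi} with a M\"obius transformation of the half-plane
fixing $0$, so that $\varphi(\omega)=\omega+O(\omega^3)$. Do the same for $\tilde\cP$. We must show
that $\tilde\varphi=\varphi$. Suppose, to the contrary, that
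\[
\tilde\varphi-\varphi=c\,\omega^{M+1}+\cdots,\qquad c\ne0,\quad M\ge2 .
\]

Let $\Pi_{m'}$ be the Faber polynomial of $\varphi$, that is, the real monic polynomial of degree
$m'$ with $\Pi_{m'}(1/\varphi(\omega))=\omega^{-m'}+O(\omega)$. Then $H_{j,m'}=-\Im\Pi_{m'}(1/w)$. So
$G_{jj}^{mm'}$ is the coefficient of $\omega^m$ in $-\Pi_{m'}(1/\varphi)$, which is a Grunsky
coefficient up to normalisation. We have
\[
\Pi_{m'}(1/\tilde\varphi)-\Pi_{m'}(1/\varphi)=-m'c\,\omega^{M-m'}+\cdots .
\]
For $m'<M$ it follows that $\tilde\Pi_{m'}=\Pi_{m'}$. Hence
\[
\tilde G_{jj}^{mm'}-G_{jj}^{mm'}=
\begin{cases}0,&m+m'<M,\\ m'c,&m+m'=M.\end{cases}
\]

At $h=0$ the data in \eqref{eq:scat} depend only on the angle. By \eqref{eq:bigT}, the maps
$\tilde{\mathbf T}$ and $\mathbf T$ are block diagonal and differ only in their $j$-th blocks. Modulo
$\eps^{M+1}$, the difference is
\[
-\frac{c\,\eps^M}{2\pi}\,T_j\,\mathcal N,\qquad \mathcal N:=\sum_{m+m'=M}[d_{m'},\cdot]\,d_m .
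\]
The map $\mathcal N$ has trace zero, so the determinants of the two blocks agree modulo $\eps^{M+1}$.
The coefficient of $\eps^M$ in $\tilde\cF-\cF$ is therefore $c/(4\pi)$ times the sum
\eqref{eq:trace} with $T_j$ replaced by $T_j\mathcal N$. This coefficient vanishes. All entries of the
other $T_i$ are non-zero, so all entries of $T_j\mathcal N$ vanish. Thus
\[
\sum_{m+m'=M}d_m\otimes d_{m'}=0\qquad\text{in }\mathbb R^2\otimes\mathbb R^2 .
\]
By \eqref{eq:beta} and \eqref{eq:T0}, the component of this tensor along
$\mathfrak d_1\otimes\mathfrak d_{(M-1)\bmod2}$ is a non-zero multiple of
\begin{equation}\label{eq:B}
\mathsf B_M(\gamma):=\sum_{1\le m<M,\ m\text{ odd}}
\Gamma(m\gamma+1)\,\Gamma((M-m)\gamma+1)\,\vartheta_m\vartheta_{M-m}.
\end{equation}

The function $\mathsf B_M$ is meromorphic, and it is not identically zero. To see this, let
$\gamma\to\infty$ in $\gamma_0+2\Z$ with $\gamma_0$ irrational. The factors $\vartheta_m$ then stay
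constant and non-zero. By Stirling's formula, the terms with $m\in\{1,M-1\}$ exceed all the others by
an exponential factor, and if both are present they are equal.

By condition (iii), $\mathsf B_M(\gamma_j)\ne0$, which is a contradiction. So
$\tilde\varphi=\varphi$. Together with $\tilde\Phi=\Phi$, this proves Theorem \ref{thm:smooth}(c).
\qed

\begin{proof}[Proof of Theorem \ref{thm:main}]
The angles of $\cP$ are distinct. By Theorem \ref{thm:smooth}(a), the two analytic vertices are
therefore $V_j$ and $\tilde V_j$ for the same $j$. Place the polygons as in Theorem
\ref{thm:smooth}(c). By part (b) and analyticity, they coincide in a neighbourhood of $V_j$. Let $w$
and $\tilde w$ be the conformal maps from part (c). The function $\tilde w\circ w^{-1}$ is holomorphic
in a small upper half-disc centred at $0$, and it is continuous and real on the diameter. By Schwarz
reflection, it is holomorphic at $0$. It differs from the identity by a flat function, so it is the
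identity. The holomorphic maps $w^{-1}$ and $\tilde w^{-1}$ thus agree on an open set, and hence on
the whole half-plane. Their images $\cP$ and $\tilde\cP$ coincide.
\end{proof}

\subsection{Examples}
\begin{example}
For $k=1$, formula \eqref{eq:E} gives
\[
\mathsf E_1=-\frac{1}{2\pi}\int_{-\infty}^\infty\frac{2y\,\dr y}{\sinh\alpha y}=-\frac{\pi}{2\alpha^2}.
\]
Let $\kappa_\pm$ be the curvatures of the two sides at the vertex, taken positive for convex sides.
Then $\frac12(\rho_1^++\rho_1^-)=-\frac12(\kappa_++\kappa_-)\cot\frac\alpha2$. Modulo $h^2$, the
invariant $\mathfrak a$ equals $\cot^2\frac{\pi^2}{2\alpha'}$, where
\[
\alpha'=\alpha-\frac{\kappa_++\kappa_-}{2\lambda}\cot\frac\alpha2 .
\]
To first order, then, a curved corner reflects waves as strongly as a straight corner of angle
$\alpha'$. The difference $\kappa_+-\kappa_-$ is recovered from $\mathfrak b$.
\end{example}

\begin{example}
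Almost every convex $n$-gon with straight sides is non-resonant. Indeed, on the space of such
polygons each excluded relation is the vanishing of a non-constant real analytic function. By Theorem
\ref{thm:main}, almost every straight convex $n$-gon is determined by its spectrum among all
curvilinear $n$-gons with analytic sides. Now bend the sides of such a polygon in any way that
preserves its angles and side lengths and keeps $V_1$ analytic. This produces an infinite-dimensional
family. All its members have the same quasi-eigenvalues, so their spectra agree up to $o(1)$. By
Theorem \ref{thm:main}, no two non-congruent members have spectra that agree up to $O(m^{-\infty})$.
\end{example}

\end{document}
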